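# Correction terms for first passage percolation on hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give i.i.d. weights to the edges of a Cayley graph, and consider the time needed to leave, or to cover, the word ball of radius $N$. On a regular tree these times are the extremes of a branching random walk, and they are known up to a bounded error. We reach the same precision on every Cayley graph of every non-elementary hyperbolic group, for weights bounded away from $0$ and $\infty$. Each of the two times equals $vN+\frac{3}{2\theta}\log N+O(1)$, with $v$ and $\theta$ read off from a pressure function. The proof carries over the barrier method that Pain and Sénizergues used for weighted recursive trees. We also show that the covering time and the radius of the growing ball have bounded fluctuations on every non-amenable Cayley graph.

## 1 Introduction

First passage percolation assigns independent random weights to the edges of a graph and studies the resulting metric. On a regular tree, the distances from the root form a branching random walk. The smallest and largest distances to level $N$ are then given by a linear term, Bramson's logarithmic correction and a tight remainder [1, 8]. Once the graph has cycles, a distance is a minimum over many paths and the branching structure is lost. Benjamini and Zeitouni [7] proved that on lattices of hyperbolic spaces the distance from the origin to a sphere is still tight around its mean, but their argument does not locate that mean. We determine it up to a bounded error for all non-elementary hyperbolic groups, and we do the same for the time needed to cover a ball.

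### 1.1 Definition of the model and assumptions

**Passage times.** Let $\Gamma$ be an infinite group with identity $o$, and let $S\not\ni o$ be a finite symmetric generating set. The Cayley graph has edges $\{g,gs\}$ with $s\in S$. We write $d$ for its graph distance and $|g|=d(o,g)$. The edges carry i.i.d. weights $(\omega_e)$ with law $\nu$, and $T(x,y)$ is the smallest total weight of a path from $x$ to $y$. The *exit time* and the *covering time* are
$$
\tau_N=\min_{|g|=N}T(o,g),\qquad \kappa_N=\max_{|g|\le N}T(o,g).
$$

**Assumptions.** Let $a$ and $b$ be the infimum and supremum of the support of $\nu$. We always assume
$$
0<a<b<\infty. \tag{$\mathcal H_1$}
$$
Except in Theorem 1.3, we also assume
$$
\Gamma\text{ is hyperbolic and not virtually cyclic,}\qquad \max\big(\nu(\{a\}),\nu(\{b\})\big)<\frac1{|S|-1}. \tag{$\mathcal H_2$}
$$
The second condition holds whenever $\nu$ has no atoms. Some such condition is needed: on a tree, if the edges of weight $a$ percolate, then $\tau_N-aN$ is tight.

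The *pressure* is
$$
\Lambda(\zeta)=\lim_{N\to\infty}\frac1N\log\sum_{|g|=N}\mathbb E\big[e^{-\zeta T(o,g)}\big],\qquad \zeta\in\mathbb R .
$$
We show in Sections 2 and 3 that $\Lambda$ exists, is analytic and is strictly convex, and that
$$
\theta\Lambda'(\theta)=\Lambda(\theta) \tag{1.1}
$$
has exactly two solutions $\theta_2<0<\theta_1$. We put $v_i=-\Lambda'(\theta_i)$, so that $a\le v_1<v_2\le b$, and
$$
z_i(N)=v_iN+\frac{3}{2\theta_i}\log N .
$$

### 1.2 Main results

**Theorem 1.1.** *Under $(\mathcal H_1)$ and $(\mathcal H_2)$, the sequences $(\tau_N-z_1(N))_{N\ge1}$ and $(\kappa_N-z_2(N))_{N\ge1}$ are tight, and bounded in $L^p$ for every $p<\infty$. In particular,*
$$
\mathbb E[\tau_N]=v_1N+\frac{3}{2\theta_1}\log N+O(1),\qquad \mathbb E[\kappa_N]=v_2N-\frac{3}{2|\theta_2|}\log N+O(1).
$$

This is an immediate consequence of the following tail bounds.

**Theorem 1.2.** *Under $(\mathcal H_1)$ and $(\mathcal H_2)$, there are $C,c>0$ such that, for all $N\ge1$ and $x\ge0$,*
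$$
\begin{aligned}
\mathbb P(\tau_N\le z_1(N)-x)&\le C(1+x)e^{-\theta_1x}, &\mathbb P(\tau_N\ge z_1(N)+x)&\le Ce^{-cx},\\
\mathbb P(\kappa_N\ge z_2(N)+x)&\le C(1+x)e^{-|\theta_2|x}, &\mathbb P(\kappa_N\le z_2(N)-x)&\le Ce^{-cx}.
\end{aligned}
$$

One step of the proof needs no hyperbolicity. Let $\rho_t=\max\{|g|:T(o,g)\le t\}$ be the outer radius of the set reached by time $t$.

**Theorem 1.3.** *Let $\Gamma$ be non-amenable and assume $(\mathcal H_1)$. There are $C,c>0$ such that, if $F$ is any of the variables $\rho_t$ or $\kappa_N$ and $\operatorname{med}F$ is a median of $F$, then*
$$
\mathbb P(|F-\operatorname{med}F|\ge x)\le Ce^{-cx},\qquad x\ge0 .
$$
*The same holds for $F=\tau_N$ if every $g\in\Gamma$ lies within a fixed distance of an element longer than $g$.*

### 1.3 Application to the growing ball

Let $r_t=\max\{N\ge0:\kappa_N\le t\}$ be the inner radius of the set reached by time $t$. We have $\rho_t\ge N$ if and only if $\tau_N\le t$, and $r_t\ge N$ if and only if $\kappa_N\le t$. Inverting $z_1$ and $z_2$ in Theorem 1.1 therefore locates both edges of the interface.

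**Corollary 1.4.** *Under $(\mathcal H_1)$ and $(\mathcal H_2)$, the following families, indexed by $t\ge1$, are tight:*
$$
\rho_t-\frac t{v_1}+\frac{3}{2\theta_1v_1}\log t,\qquad r_t-\frac t{v_2}-\frac{3}{2|\theta_2|v_2}\log t .
$$

### 1.4 Related works and comments

The coefficient $3/2$ goes back to Bramson [8]. For branching random walks, and hence for Cayley graphs that are trees, it is due to Addario-Berry and Reed [1] and to Hu and Shi [15]. Aïdékon [2] proved convergence in law. A counterpart for the Fisher–KPP equation on trees appears in [3].

Tightness of $\tau_N-\mathbb E[\tau_N]$ on trees was proved by Dekking and Host [12], using a recursion. Benjamini and Zeitouni [7] extended the recursion to a class of graphs containing suitable disjoint copies of themselves, which includes lattices of hyperbolic spaces. Theorem 1.3 needs no such self-similarity.

First passage percolation on general hyperbolic graphs and groups was studied by Benjamini and Tessera [6] and by Basu and Mj [5]. The latter obtained velocities in typical directions, coalescence of optimal paths, and linear growth of the variance along a geodesic. Thus individual passage times fluctuate on the scale $\sqrt N$, while their extremes fluctuate on the scale $1$. To our knowledge, the logarithmic term was not previously known for any one-ended hyperbolic group.

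Our strategy comes from Pain and Sénizergues [19], who obtained the $3/2$ correction for the height of weighted recursive trees. Their work shows that the branching property can be dispensed with. It is enough that an exponential tilt turns counts of vertices into probabilities for one trajectory obeying ballot estimates, and that two trajectories are only weakly dependent after they separate. Barriers and two moments then locate the extremes, and a separate argument raises the probability of success to one.

Three things are different here. The tilted trajectory does not have independent increments. Two branches of a geodesic spanning tree may run side by side long after they split. Finally, the last step of [19], which moves weight to the root, is replaced by a spectral gap.

Several other tools are borrowed:

- The renewal argument of Section 3 is in the spirit of Ornstein–Zernike theory [10] and of Kesten's pattern theorem [17].
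- The rotation argument in the appendix was used for branching random walks by McDiarmid [20] and in [1].
- The spectral gap of Bernoulli shifts is classical, see [18]. Its use to obtain concentration follows Gromov and Milman [14].

We use both bounds in $(\mathcal H_1)$ throughout, so exponential weights are not covered. We also do not prove convergence in law.

### 1.5 Overview of the paper

Section 2 codes the spheres, up to bounded errors, by paths in a finite directed graph, and shows that trajectories can be cut and pasted at bounded cost. Section 3 studies the pressure and gives the many-to-one lemma. Sections 4 and 5 contain the two moment computations, which treat $\tau_N$ and $\kappa_N$ together. Section 6 proves Theorems 1.3 and 1.2. The ballot estimates are proved in the appendix.

The constants $C,c>0$ may change from line to line. They depend only on $\Gamma,S,\nu$ and on the tilt under consideration. We write $A\asymp B$ when $cB\le A\le CB$.

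## 2 Geodesics and their coding

### 2.1 Tubes and highways

A *geodesic* is a shortest path for $d$, and an *optimal path* is a path realizing $T$. A piece of an optimal path with $k$ edges has endpoints at distance at least $ak/b$. By the Morse lemma [9, III.H.1.7], there is therefore an integer $R\ge1$ with the following property. For all weights in $[a,b]$, an optimal path and a geodesic with the same endpoints are within Hausdorff distance $R$.

For a geodesic $\gamma=(\gamma_i)$, let $\gamma[i,j]$ be its part between $\gamma_i$ and $\gamma_j$. The *tube* of $\gamma[i,j]$ is the set of edges with both endpoints within distance $R$ of it. Then $T(\gamma_i,\gamma_j)$ depends only on the weights in this tube, and for $i\le j\le k$,
$$
0\le T(\gamma_i,\gamma_j)+T(\gamma_j,\gamma_k)-T(\gamma_i,\gamma_k)\le 2Rb. \tag{2.1}
$$
If $\gamma_0=o$, the vertices of the tube of $\gamma[i,j]$ have word length in $[i-R,j+R]$. This is how we usually check that two sets of edges are disjoint.

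Set $a'=(2a+b)/3$, $b'=(a+2b)/3$ and $R'=R+1$. Choose an integer $\ell$ with $(b'-a')(\ell-R')>4Rb$, and let $L=\lceil(1+2b/a)(\ell+2R)\rceil$. We say that $\gamma$ has a *highway at $\sigma$* if

- the edges of $\gamma[\sigma-\ell,\sigma+\ell]$ have weight at most $a'$, and
- all other edges of the ball of radius $L$ around $\gamma_\sigma$ have weight at least $b'$.

This event has positive probability, and the weights remain independent conditionally on it.

**Lemma 2.1.** *Suppose that $\gamma$ has a highway at $\sigma$, and let $i\le\sigma-\ell$ and $j\ge\sigma+\ell$. Every optimal path from $\gamma_i$ to $\gamma_j$ runs along $\gamma[\sigma-R',\sigma+R']$ in the forward direction.*

*Proof.* Let $\pi$ be such a path. For $i\le k\le j$, let $y(k)$ be its first vertex at distance $k-i$ from $\gamma_i$. This vertex is within $R$ of some $\gamma_{k'}$, and then $|k-k'|\le R$. Hence $d(y(k),\gamma_k)\le2R$.

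An optimal path with endpoints within $\ell+2R$ of $\gamma_\sigma$ has at most $(b/a)(2\ell+4R)$ edges, so it stays in the ball of radius $L$. This applies to the part of $\pi$ from $y(\sigma-\ell)$ to $y(\sigma-R')$. That part has at least $\ell-R'$ edges, and its weight is at most
$$
4Rb+a'(\ell-R')<b'(\ell-R').
$$
It must therefore use an edge of $\gamma[\sigma-\ell,\sigma+\ell]$. So $\pi$ visits some $\gamma_r$ with $\sigma-\ell\le r\le\sigma-R'$, no later than $y(\sigma-R')$. By symmetry, $\pi$ visits some $\gamma_{r'}$ with $\sigma+R'\le r'\le\sigma+\ell$. This visit comes after $y(\sigma-R')$, by the definition of that vertex.

Between the two visits, $\pi$ stays in the ball. An excursion away from $\gamma[\sigma-\ell,\sigma+\ell]$, from $\gamma_k$ to $\gamma_{k'}$, would have at least $\max(1,|k-k'|)$ edges of weight at least $b'$. Following $\gamma$ is strictly cheaper. Hence $\pi$ follows $\gamma[r,r']$. $\square$

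### 2.2 Coding the spheres

We use three standard facts about $\Gamma$.

1. For some $\delta>0$, the Gromov product $(x|y)=\frac12(|x|+|y|-d(x,y))$ satisfies $(x|z)\ge\min((x|y),(y|z))-\delta$ for all $x,y,z$.
2. There is a finite directed graph with edges labelled by $S$ and a starting state from which all states can be reached, with the following property. Multiplying the labels gives a bijection from the paths issued from the starting state onto $\Gamma$, and each such path has the word length of its image [11]. We call this graph the *automaton*.
3. There is $D_0$ such that, for all $g,h\in\Gamma$, some $u$ with $|u|\le D_0$ satisfies $|guh|\ge|g|+|h|-D_0$ [4, 13].

A version of the next lemma appears in [13]. We include a short proof.

**Lemma 2.2.** *There are $D$ and a strongly connected component $\mathcal C$ of the automaton such that every $g\in\Gamma$ can be written $g=u\bar wu'$, where $|u|,|u'|\le D$ and $\bar w$ is the product of the labels of a path in $\mathcal C$.*

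*Proof.* Take $D=3D_0+4\delta$. Suppose that each of the $r$ components fails, and let $g_1,\dots,g_r$ be corresponding elements with no such expression. Empty paths are allowed, so $|g_i|>D$.

Let $h_0,\dots,h_{m-1}$ be the list $g_1,\dots,g_r$ repeated $r$ times. Define $p_0=o$ and $p_{j+1}=p_ju_jh_j$, with $u_j$ given by the third fact. Then
$$
|p_{j+1}|\ge|p_j|+\delta,\qquad (p_j|p_{j+1})\ge|p_j|-D_0 .
$$
Downward induction on $j$ gives $(p_j|p_m)\ge|p_j|-D_0-\delta$.

Let $y_j$ be the vertex of length $|p_j|$ on the geodesic that the automaton assigns to $p_m$. Then $(p_j|y_j)\ge|p_j|-D_0-2\delta$, so $d(p_j,y_j)\le2D_0+4\delta$. It follows that $h_j=u\,(y_j^{-1}y_{j+1})\,u'$ with $|u|,|u'|\le D$.

The path coding $p_m$ changes component at most $r-1$ times. During one of the $r$ repetitions it therefore stays in a single component. The element $g_i$ attached to that component then has the forbidden expression, a contradiction. $\square$

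Since $\Gamma$ is infinite, $\mathcal C$ contains a cycle. Fix a state $q\in\mathcal C$, and let $\mathcal C_0$ be its cyclic class. Fix an even multiple $M$ of the period of $\mathcal C$ such that $M>2(L+R)$ and any two states of $\mathcal C_0$ are joined by a path of length $M$.

A *block* is a path of length $M$ in $\mathcal C$ starting in $\mathcal C_0$. Let $\mathcal W_n$ be the set of paths made of $n$ blocks, with $\mathcal W_0=\mathcal C_0$. Reading the labels of $w\in\mathcal W_n$ from $o$ gives a geodesic $\gamma^w$, and we put $x_k(w)=\gamma^w_{kM}$. With $n=\lfloor N/M\rfloor$, the following hold.

- **(C1)** A path in $\mathcal C$ is determined by its initial state and the product of its labels.
- **(C2)** Every $g$ with $|g|=N$ equals $u\,x_n(w)\,u'$ for some $w\in\mathcal W_n$ and $|u|,|u'|\le C$.
- **(C3)** Every $w\in\mathcal W_n$ extends in $\mathcal C$ to a path coding an element of length $N$.

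For (C1), prepend a fixed path from the starting state. For (C2), lengthen or shorten the path of Lemma 2.2 by a bounded amount at each end.

### 2.3 Cutting and pasting

For $w\in\mathcal W_n$, let $\mathbf t(w)=(T(o,x_k(w)))_{0\le k\le n}$. For sequences $f=(f_0,\dots,f_n)$ and $g=(g_0,\dots,g_m)$ starting at $0$, put
$$
f\oplus g=(f_0,\dots,f_n,f_n+g_1,\dots,f_n+g_m).
$$

**Lemma 2.3.** *Let $n,m\ge1$, $w'\in\mathcal W_n$ and $w''\in\mathcal W_m$. Let $w\in\mathcal W_{n+m}$ begin with the first $n-1$ blocks of $w'$ and end with $w''$. The three trajectories can be coupled so that $\mathbf t(w')$ and $\mathbf t(w'')$ are independent and*
$$
\|\mathbf t(w)-\mathbf t(w')\oplus\mathbf t(w'')\|_\infty\le C .
$$

*Proof.* Compute $\mathbf t(w)$ from $\omega$, and realize $\mathbf t(w'')$ as $(T(x_n(w),x_{n+k}(w)))_k$. Compute $\mathbf t(w')$ from weights that agree with $\omega$ on the tube of the first $n-1$ blocks and are resampled elsewhere. As $M>2R$, this tube is disjoint from the tube of the last $m$ blocks, which gives independence. The trajectories $\mathbf t(w)$ and $\mathbf t(w')$ agree up to time $n-1$ and have increments bounded by $Mb$. We conclude with (2.1). $\square$

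The lemma is used in two directions. Each $w\in\mathcal W_{n+m}$ can be cut into a pair $(w',w'')$, and this map is injective. Each pair can be pasted into some $w$ by replacing the last block of $w'$ with a connecting block, and this map is boundedly many-to-one. Define
$$
Z_n(\zeta)=\sum_{w\in\mathcal W_n}\mathbb E\big[e^{-\zeta T(o,x_n(w))}\big].
$$
For real $\zeta$ we obtain $Z_{n+m}(\zeta)\asymp Z_n(\zeta)Z_m(\zeta)$. By Fekete's lemma, there is $\lambda(\zeta)$ such that
$$
Z_n(\zeta)\asymp e^{n\lambda(\zeta)}. \tag{2.2}
$$
By (C1)–(C3) and translation invariance, the sum defining $\Lambda$ is comparable to $Z_{\lfloor N/M\rfloor}(\zeta)$. Thus $\Lambda$ exists and equals $\lambda/M$.

## 3 Change of measure and many-to-one

### 3.1 Renewal at highways

**Proposition 3.1.** *Let $\zeta_0\in\mathbb R$. The function $\lambda$ extends analytically to a complex neighbourhood of $\zeta_0$ on which, uniformly,*
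$$
Z_n(\zeta)=\big(\beta(\zeta)+O(e^{-cn})\big)e^{n\lambda(\zeta)},
$$
*where $\beta$ is analytic and $\beta(\zeta_0)>0$. Moreover, $\lambda''(\zeta_0)>0$.*

*Proof.* Fix a block $w^*$ from $q$ to $q$. Call the $k$-th block of $w$ *good* if it equals $w^*$ and $\gamma^w$ has a highway at $(k-\frac12)M$. Let $Z_n^\circ(\zeta)$ be the contribution to $Z_n(\zeta)$ of the event that no block is good.

**Step 1: good blocks are frequent.** We claim that
$$
Z_n^\circ(\zeta_0)\le(1-c)^{\lfloor n/3\rfloor}Z_n(\zeta_0). \tag{3.1}
$$
Take $k\in\{2,5,8,\dots\}$ with $k<n$. Let $E$ be the event that no earlier block in this progression is good, and set
$$
\Phi(w)=\mathbb E\big[e^{-\zeta_0T(o,x_{k-2})};E\big]\;\mathbb E\big[e^{-\zeta_0T(x_{k+1},x_n)}\big].
$$
This does not depend on the blocks $k-1,k,k+1$ of $w$. By (2.1) and disjointness of the edge sets involved,
$$
\mathbb E\big[e^{-\zeta_0T(o,x_n)};E\big]\le C\Phi(w).
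$$

Now replace these three blocks by a block ending at $q$, the block $w^*$, and a block starting at $q$, keeping the path admissible. The ball around the centre of block $k$ is disjoint from the edge sets appearing in $\Phi$. So the modified path satisfies
$$
\mathbb E\big[e^{-\zeta_0T(o,x_n)};E,\ \text{block }k\text{ is good}\big]\ge c\,\Phi(w).
$$
The modification is boundedly many-to-one. Summing over $w$, we see that requiring block $k$ not to be good removes a fraction at least $c$ of the remaining mass. Iterating gives (3.1).

**Step 2: factorization.** Fix $w$ and write $\gamma=\gamma^w$. Suppose that the good blocks have centres $\sigma_1<\dots<\sigma_r$, with $r\ge1$. By Lemma 2.1, $T(o,x_n)=t_0+\dots+t_r$, where for $0<i<r$,
$$
t_i=\omega(\gamma[\sigma_i,\sigma_i+R'])+T(\gamma_{\sigma_i+R'},\gamma_{\sigma_{i+1}-R'})+\omega(\gamma[\sigma_{i+1}-R',\sigma_{i+1}]).
$$
Here $\omega(\cdot)$ is the weight of a path. The terms $t_0$ and $t_r$ are defined in the same way, with a highway at one end only.

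Call the smaller word length of the endpoints of an edge its *level*. Since $R'>R$, the variable $t_i$ involves only edges with level in $[\sigma_i,\sigma_{i+1})$. So does the event that no block strictly between these two is good. Condition on the $r$ highways. The weights remain independent, so the $r+1$ pieces are independent. By translation invariance, the law of each piece depends only on the blocks that it contains. These blocks can be chosen separately for each piece, because $w^*$ begins and ends at $q$.

Let $p_*$ be the probability of a highway on the block $w^*$. For $k\ge1$, define
$$
I_k(\zeta)=p_*\sum\mathbb E\big[e^{-\zeta t_1};\ \text{no intermediate block is good}\ \big|\ \text{both end blocks are good}\big],
$$
where the sum is over paths of $k-1$ intermediate blocks from $q$ to $q$. Define $A_k$ for $k\ge1$ in the same way from an initial piece with $k-1$ blocks before the first good one. Define $B_k$ for $k\ge0$ from a final piece with $k$ blocks after the last good one, without the factor $p_*$. Writing generating functions in the variable $u$ in bold, we have proved
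$$
\mathbf Z=\mathbf Z^\circ+\frac{\mathbf A\,\mathbf B}{1-\mathbf I}. \tag{3.2}
$$

**Step 3: the dominant pole.** The time $t_1$ differs by a bounded amount from the passage time across the intermediate blocks. That passage time and the intermediate highways are independent of the two end highways, as $M/2>L+R$. Hence $|I_k(\zeta)|\le CZ^\circ_{k-1}(\operatorname{Re}\zeta)$ for $\zeta$ near $\zeta_0$, and similar bounds hold for $A_k$ and $B_k$. We also have
$$
Z_k^\circ(\operatorname{Re}\zeta)\le e^{|\zeta-\zeta_0|bMk}Z_k^\circ(\zeta_0).
$$
Put $u_0=e^{-\lambda(\zeta_0)}$. By (2.2) and (3.1), the functions $\mathbf Z^\circ,\mathbf A,\mathbf B,\mathbf I$ are analytic for $\zeta$ near $\zeta_0$ and $u$ in a disc of radius larger than $u_0$.

At $\zeta_0$ all coefficients are non-negative, $\mathbf A$ and $\mathbf B$ are positive for $u>0$, and $\mathbf Z$ has radius of convergence $u_0$. Thus (3.2) forces $\mathbf I(\zeta_0,u_0)=1$. Since $I_1(\zeta_0)>0$, the point $u_0$ is the only zero of $1-\mathbf I(\zeta_0,\cdot)$ in $\{|u|\le u_0\}$, and it is simple. It remains the only zero in $\{|u|\le u_1\}$ for some $u_1>u_0$.

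For $\zeta$ close to $\zeta_0$, Rouché's theorem and the implicit function theorem give a unique zero $u(\zeta)$ in that disc, simple and analytic in $\zeta$. Cauchy's formula yields
$$
Z_n(\zeta)=\beta(\zeta)u(\zeta)^{-n}+O(u_1^{-n}),\qquad \beta=\frac{\mathbf A\mathbf B}{u\,\partial_u\mathbf I}\Big|_{u=u(\zeta)} .
$$
After shrinking the neighbourhood, this is the announced expansion with $\lambda=-\log u$.

**Step 4: strict convexity.** The identity $\mathbf I(\zeta_0,u_0)=1$ defines a probability law $\mathbb Q$ for the pair $(t_1,k)$. Differentiating $\mathbf I(\zeta,e^{-\lambda(\zeta)})=1$ twice gives
$$
\lambda''(\zeta_0)\,\mathbb E_{\mathbb Q}[k]=\mathbb E_{\mathbb Q}\big[(t_1+\lambda'(\zeta_0)k)^2\big].
$$
Fix a large $k$, and consider the finitely many relevant edges outside the two end balls. If they all have weight at most $a'$, then $t_1\le a'kM+C$. If they all have weight at least $b'$, then $t_1\ge b'kM-C$. Both events have positive probability, and on each of them no intermediate block is good. So $t_1$ is not a function of $k$, and $\lambda''(\zeta_0)>0$. $\square$

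### 3.2 The critical parameters

**Lemma 3.2.** *Equation (1.1) has exactly one positive and one negative solution.*

*Proof.* The derivative of $\zeta\Lambda'-\Lambda$ is $\zeta\Lambda''$, which gives uniqueness on each half-line. For existence, put $\xi=a$ when $\zeta>0$ and $\xi=b$ when $\zeta<0$. For $|\zeta|$ large,
$$
\Lambda(\zeta)\le\log\big((|S|-1)\,\mathbb E[e^{-\zeta\omega_e}]\big)<-\zeta\xi .
$$
For $\zeta<0$, the first inequality comes from bounding $T$ by the weight of a geodesic. For $\zeta>0$, it comes from summing over self-avoiding paths of length at least $N$. The second follows from $(\mathcal H_2)$, because $e^{\zeta\xi}\mathbb E[e^{-\zeta\omega_e}]\to\nu(\{\xi\})$.

In the other direction, let $\eta>0$ and require all weights in the tube of one geodesic to be within $\eta$ of $\xi$. This gives $\Lambda(\zeta)\ge-\zeta\xi-\eta|\zeta|-C_\eta$. Finally, $\Lambda(0)>0$ because $\Gamma$ has exponential growth.

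On each half-line, $(\Lambda(\zeta)+\zeta\xi)/|\zeta|$ thus tends to $+\infty$ at $0$, takes a negative value, and has a non-negative lower limit at infinity. At its minimum the derivative of $\Lambda(\zeta)/\zeta$ vanishes, which is (1.1). $\square$

### 3.3 Many-to-one

From now on, $\theta$ is either $\theta_1$ or $\theta_2$, and $v=-\Lambda(\theta)/\theta$ is the corresponding $v_i$. The *trajectory* of $w\in\mathcal W_n$ is
$$
V_k(w)=\theta\big(T(o,x_k(w))-vMk\big),\qquad 0\le k\le n .
$$
For both signs of $\theta$, we are interested in its smallest terminal value. By (2.2),
$$
\mathfrak z_n:=\sum_{w\in\mathcal W_n}\mathbb E[e^{-V_n(w)}]=Z_n(\theta)e^{-n\lambda(\theta)}\asymp1 .
$$
Define a probability law on trajectories by
$$
\mathbf P_n(E)=\mathfrak z_n^{-1}\sum_{w\in\mathcal W_n}\mathbb E\big[e^{-V_n(w)};V(w)\in E\big].
$$
The next statement is a rewriting of this definition.

**Lemma 3.3 (Many-to-one).** *For measurable $F\ge0$,*
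$$
\sum_{w\in\mathcal W_n}\mathbb E[F(V(w))]=\mathfrak z_n\,\mathbf E_n\big[e^{V_n}F(V)\big].
$$

Two properties replace the independence of increments. Let $\mathbf P_n*\mathbf P_m$ be the law of the concatenation of independent trajectories with laws $\mathbf P_n$ and $\mathbf P_m$. Let $E^K$ be the $K$-neighbourhood of $E$ for the supremum norm.

**(P1)** There is $K$ such that, for all $n,m\ge1$ and all Borel sets $E$,
$$
\mathbf P_{n+m}(E)\le C\,(\mathbf P_n*\mathbf P_m)(E^K),\qquad (\mathbf P_n*\mathbf P_m)(E)\le C\,\mathbf P_{n+m}(E^K).
$$

**(P2)** Uniformly for $s$ in a complex neighbourhood of $0$,
$$
\mathbf E_n[e^{sV_n}]=\big(H(s)+O(e^{-cn})\big)e^{n\psi(s)},
$$
where $H$ and $\psi$ are analytic, $H(0)=1$, $\psi(0)=\psi'(0)=0$ and $\psi''(0)>0$.

Property (P1) is Lemma 2.3 used in its two directions. Property (P2) is Proposition 3.1 with $\psi(s)=\lambda(\theta-s\theta)-(1-s)\lambda(\theta)$. The equality $\psi'(0)=0$ is exactly (1.1). In the appendix we deduce the following estimates from these two properties.

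**Lemma 3.4.** *Write $f_k=V_k-\varepsilon k$.*

*(i) For $n\ge1$, $|\varepsilon|\le2/\sqrt n$ and $x,y\ge0$,*
$$
\mathbf P_n\Big(\min_{k\le n}f_k\ge-x,\ f_n+x\in[y,y+1]\Big)\le C(1+x)(1+y)\,n^{-3/2}.
$$

*(ii) There is $K_1$ such that, for large $n$ and $\varepsilon=\frac{3\log n}{2n}$,*
$$
\mathbf P_n\Big(\min_{k\le n}f_k\ge-K_1,\ f_n\le K_1\Big)\ge c\,n^{-3/2}.
$$

## 4 Lower bound for the minimum

### 4.1 Preliminaries

In this section and the next, we fix $n\ge1$ and set
$$
\varepsilon=\frac{3\log n}{2n}\le\frac2{\sqrt n},\qquad f_k(w)=V_k(w)-\varepsilon k,\qquad \alpha_m=\frac{e^{\varepsilon m}}{(1+m)^{3/2}} .
$$
The function $m\mapsto\log\alpha_m$ is convex and is non-positive at $0$ and at $n$. Together with $e^{\varepsilon n}=n^{3/2}$, this gives, for $0\le m\le n$,
$$
\alpha_m\le1,\qquad \alpha_m\alpha_{n-m}\le C\big(1+\min(m,n-m)\big)^{-3/2}. \tag{4.1}
$$
Apply Lemmas 3.3 and 3.4(i), summing over unit intervals for the terminal value. For $0\le m\le n$ and $x,y\ge0$, we get
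$$
\sum_{w\in\mathcal W_m}\mathbb P\Big(\min_{k\le m}f_k(w)\ge-x,\ f_m(w)\le y-x\Big)\le C\alpha_m(1+x)(1+y)e^{y-x}. \tag{4.2}
$$

For $w\in\mathcal W_n$ and $j\le n$, define the *trajectory restarted at $j$* by
$$
f_k^{(j)}(w)=\theta\big(T(x_j,x_{j+k})-vMk\big)-\varepsilon k .
$$
It depends only on the tube of the last $n-j$ blocks. It has the law of $f(w'')$, where $w''\in\mathcal W_{n-j}$ is formed by these blocks. By (2.1),
$$
|f_{j+k}(w)-f_j(w)-f_k^{(j)}(w)|\le C. \tag{4.3}
$$

### 4.2 Proof of the lower bound

**Proposition 4.1.** *For $x\ge0$,*
$$
\mathbb P\Big(\min_{w\in\mathcal W_n}V_n(w)\le\tfrac32\log n-x\Big)\le C(1+x)e^{-x}.
$$

*Proof.* We may take $x$ to be an integer. Suppose that $f_n(w)\le-x$. Let $k$ be a time at which $f(w)$ is minimal, and let $u\ge x$ be the integer with $-u-1<f_k(w)\le-u$.

The prefix $w'\in\mathcal W_k$ of $w$ stays above $-u-1$ and ends below $-u$. By (4.2), the expected number of such prefixes is at most $C\alpha_k(1+u)e^{-u}$.

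Suppose that $k<n$. The increments of $f$ are bounded, so by (4.3) the trajectory restarted at $k+1$ stays above $-C$ and ends below $u-x+C$. Fix $w'$ and the next block, for which there are boundedly many choices. The event that some continuation has these two properties involves only vertices of length at least $(k+1)M-R$. It is therefore independent of $f(w')$. By (4.2), its probability is at most
$$
\min\big(1,\,C\alpha_{n-k}(1+u-x)e^{u-x}\big)\le C\big(\alpha_{n-k}(1+u-x)e^{u-x}\big)^{3/4}.
$$
For $k=n$ there is no continuation to consider, and the right-hand side is at least $1$.

A union bound over $k$, $u$ and $w'$, together with $\alpha_k\le\alpha_k^{3/4}$, now bounds the probability in the statement by
$$
Ce^{-x}\sum_{k=0}^n(\alpha_k\alpha_{n-k})^{3/4}\sum_{u\ge x}(1+u)(1+u-x)^{3/4}e^{-(u-x)/4}.
$$
The inner sum is at most $C(1+x)$. The outer sum is bounded by (4.1), since $9/8>1$. $\square$

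## 5 Upper bound for the minimum

### 5.1 Strategy

Let $G$ be the set of trajectories with $\min_{k\le n}f_k\ge-K_1$ and $f_n\le K_1$, and put
$$
Q_n=\#\{w\in\mathcal W_n:f(w)\in G\}.
$$
We show that $\mathbb E[Q_n]\ge c$ and $\mathbb E[Q_n^2]\le C$ for large $n$. The Cauchy–Schwarz inequality then gives the following.

**Proposition 5.1.** *For large $n$,*
$$
\mathbb P\Big(\min_{w\in\mathcal W_n}V_n(w)\le\tfrac32\log n+K_1\Big)\ge c .
$$

### 5.2 First moment

On $G$ we have $|V_n-\frac32\log n|\le K_1$. By Lemmas 3.3 and 3.4(ii),
$$
\mathbb E[Q_n]\ge c\,n^{3/2}\,\mathbf P_n(G)\ge c .
$$

### 5.3 Second moment

Two paths may stay close in $\Gamma$ long after their codes differ, so we define their separation time geometrically. For $w,w'\in\mathcal W_n$, let $i^*$ be the largest $i$ with $d(\gamma_i^w,\gamma_i^{w'})\le4R$, and set
$$
j=j(w,w')=\min\big(n,\lfloor i^*/M\rfloor+1\big).
$$
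This index has two properties.

First, $d(x_j(w),x_j(w'))\le4R+2M$. Hence $|f_j(w)-f_j(w')|\le C$. By (C1), given $w$ and $j$, there are boundedly many choices for the first $j$ blocks of $w'$.

Second, $f^{(j)}(w')$ is independent of $f(w)$. This is trivial for $j=n$. For $j<n$, suppose that the tubes of $\gamma^w$ and $\gamma^{w'}[jM,nM]$ meet. Then $d(\gamma^{w'}_i,\gamma^w_{i'})\le2R$ for some $i\ge jM$ and some $i'$. Comparing word lengths gives $|i-i'|\le2R$, so $d(\gamma_i^{w'},\gamma_i^w)\le4R$. This contradicts $i>i^*$.

Suppose that both trajectories are in $G$ and that $f_j(w)\in[y-K_1,y+1-K_1]$, with $y$ a non-negative integer. By (4.3), $f^{(j)}(w')$ stays above $-y-C$ and ends below $-y+C$. We use independence, and then sum over the last $n-j$ blocks of $w'$ with (4.2). This gives the many-to-two bound
$$
\mathbb E[Q_n^2]\le C\sum_{j=1}^n\sum_{y\ge0}\alpha_{n-j}(1+y)e^{-y}\sum_{w\in\mathcal W_n}\mathbb P\big(f(w)\in G,\ f_j(w)+K_1\in[y,y+1]\big).
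$$

To bound the last sum, apply Lemma 3.3, cut at time $j$ with (P1), and apply Lemma 3.4(i) to each part. The first part starts within $O(1)$ of the barrier and ends at height $y+O(1)$ above it. The second starts at that height and ends within $O(1)$ of the barrier. The sum is therefore at most
$$
Ce^{\varepsilon n}\,\frac{1+y}{(1+j)^{3/2}}\,\frac{1+y}{(1+n-j)^{3/2}}=C(1+y)^2\alpha_j\alpha_{n-j}.
$$
Summing over $y$ and using (4.1),
$$
\mathbb E[Q_n^2]\le C\sum_{j=1}^n\alpha_j\alpha_{n-j}^2\le C .
$$
This proves Proposition 5.1.

## 6 Concentration and proof of the main results

For a function $F$ of the weights and $s\in S$, let $F^s$ be the same function evaluated with the origin translated to $s$.

**Lemma 6.1.** *Let $\Gamma$ be non-amenable. There are $C,c>0$ such that, whenever $|F^s-F|\le A$ for all $s\in S$ and some $A>0$,*
$$
\mathbb P(|F-\operatorname{med}F|\ge x)\le Ce^{-cx/A},\qquad x\ge0 .
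$$

*Proof.* We first recall why every $F\in L^2$ satisfies
$$
\operatorname{Var}(F)\le C\sum_{s\in S}\mathbb E[(F^s-F)^2]. \tag{6.1}
$$
Write the orthogonal Hoeffding decomposition $F-\mathbb E[F]=\sum_JF_J$, indexed by non-empty finite sets of edges, and put $\varphi(J)=\|F_J\|_2$. Then
$$
\operatorname{Var}(F)=\sum_J\varphi(J)^2,\qquad \mathbb E[(F^s-F)^2]\ge\sum_J\big(\varphi(s^{-1}J)-\varphi(J)\big)^2 .
$$
By Kesten's criterion [16], every $\phi\in\ell^2(\Gamma)$ satisfies $\sum_g\phi(g)^2\le C\sum_{s,g}(\phi(s^{-1}g)-\phi(g))^2$. Each $J$ has a finite stabilizer, so we can apply this to $\phi(g)=\varphi(gJ)$. Dividing by the order of the stabilizer and summing over orbits gives (6.1).

Now put $P(u)=\mathbb P(F>u)$ and apply (6.1) to $\mathbf 1_{\{F>u\}}$. We get
$$
P(u)(1-P(u))\le C\big(P(u-A)-P(u+A)\big).
$$
For $u\ge\operatorname{med}F$, the left-hand side is at least $P(u+A)/2$. Hence $P(u+A)\le(1-c)P(u-A)$. Iterate this, and argue in the same way for $-F$. $\square$

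*Proof of Theorem 1.3.* We check the hypothesis of Lemma 6.1. By symmetry, a one-sided bound on $F^s-F$ is enough in each case.

The ball of radius $N$ around $s$ lies in the ball of radius $N+1$ around $o$. So $\kappa_N^s\le b+\kappa_{N+1}\le\kappa_N+2b$.

Let $g$ attain $\rho_t$, so that $T(s,g)\le t+b$. Remove the last $\lceil b/a\rceil$ edges of an optimal path from $s$ to $g$, or all its edges if there are fewer. What remains has weight at most $t$. Hence $\rho_t^s\ge\rho_t-1-\lceil b/a\rceil$.

Under the extra assumption, $\tau_{N+1}\le\tau_N+C$. Hence $\tau_N^s\le b+\tau_{N+1}\le\tau_N+C$. $\square$

*Proof of Theorem 1.2.* Set $U_N=\min_{|g|=N}\theta(T(o,g)-vN)$ and $n=\lfloor N/M\rfloor$. By (C2), $U_N+C$ is at least the minimum of boundedly many translates of $\min_{w\in\mathcal W_n}V_n(w)$. By (C3), $U_N\le\min_{w\in\mathcal W_n}V_n(w)+C$. Propositions 4.1 and 5.1 therefore give constants $C_1,c_1>0$ such that
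$$
\mathbb P\big(U_N\le\tfrac32\log N-x\big)\le C(1+x)e^{-x},\qquad \mathbb P\big(U_N\le\tfrac32\log N+C_1\big)\ge c_1. \tag{6.2}
$$
Bounded values of $N$ are absorbed in the constants. Under $(\mathcal H_2)$, the group $\Gamma$ contains a non-abelian free subgroup, so Theorem 1.3 applies.

*Exit time.* Take $\theta=\theta_1$. Then $U_N=\theta_1(\tau_N-v_1N)$, and the first part of (6.2) is the lower tail bound.

For the upper tail, let $t=z_1(N)+x$ and $N'=N+\lfloor c'x\rfloor$. The function $z_1$ is Lipschitz on $[1,\infty)$. So for $c'$ small and $x$ large, $z_1(N')+C_1/\theta_1\le t$. By (6.2),
$$
\mathbb P(\rho_t\ge N')=\mathbb P(\tau_{N'}\le t)\ge c_1 .
$$
Theorem 1.3 forces $\operatorname{med}\rho_t\ge N'-C$. Using it once more,
$$
\mathbb P(\tau_N>t)=\mathbb P(\rho_t<N)\le Ce^{-cx}.
$$

*Covering time.* Take $\theta=\theta_2$. Then $U_k=|\theta_2|\big(v_2k-\max_{|g|=k}T(o,g)\big)$. For $1\le k\le N$ we have $N/k\le1+N-k$, and so
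$$
z_2(N)-z_2(k)\ge\tfrac12v_2(N-k)-C .
$$
Summing the first part of (6.2) over $k\le N$ gives the upper tail bound for $\kappa_N$. The second part gives $\mathbb P(\kappa_N\ge z_2(N)-C)\ge c_1$. By Theorem 1.3, $\operatorname{med}\kappa_N\ge z_2(N)-C$, and the lower tail bound follows. $\square$

## Appendix A. Random walk estimates

This appendix proves Lemma 3.4 from (P1) and (P2) alone. We apply (P1) a bounded number of times in each argument. Each application costs a constant factor and moves trajectories by $O(K)$. Subtracting the drift $\varepsilon k$ commutes with concatenation, so (P1) applies to $f$ as well as to $V$.

### A.1 Gaussian estimates

**Lemma A.1.** *The following hold.*

*(a) Under $\mathbf P_n$, $V_n/\sqrt n$ converges in law to a centred Gaussian of variance $\psi''(0)$.*

*(b) $\mathbf E_n[\max_{k\le n}|V_k|]\le C\sqrt n$.*

*(c) $\sup_y\mathbf P_n(V_n\in[y,y+1])\le C/\sqrt n$.*

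*(d) For some $K_0$ and all large $n$, $\mathbf P_n(|V_n-\frac32\log n|\le K_0)\ge c/\sqrt n$.*

*Proof.* Part (a) follows from (P2) with $s=it/\sqrt n$.

For (b), take $s=\pm s_0/\sqrt n$ in (P2), with $s_0\in(0,1]$ small. This gives $\mathbf E_n[V_n^4]\le Cn^2$. By (P1), $\mathbf E_n[|V_j-V_i|^4]\le C(j-i)^2$ for $i<j\le n$. Every $V_k$ is a sum of increments over dyadic intervals, with at most one interval of each length. Hence
$$
\Big\|\max_{k\le n}|V_k|\Big\|_4\le\sum_{2^r\le n}\big(Cn2^{-r}\cdot2^{2r}\big)^{1/4}\le C\sqrt n .
$$

For (c) and (d), decrease $s_0$ so that $|\mathbf E_n[e^{itV_n}]|\le Ce^{-cnt^2}$ for $|t|\le s_0$. The Fejér kernel $\phi(x)=(1-\cos s_0x)/(\pi s_0x^2)$ satisfies
$$
\mathbf E_n[\phi(V_n-y)]=\frac1{2\pi}\int_{-s_0}^{s_0}\Big(1-\frac{|t|}{s_0}\Big)e^{-ity}\,\mathbf E_n[e^{itV_n}]\,dt .
$$
The right-hand side is at most $C/\sqrt n$. Since $\phi\ge0$ everywhere and $\phi\ge c$ on $[0,1]$, this proves (c).

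For $y=\frac32\log n$, dominated convergence shows that the right-hand side is equivalent to $(2\pi\psi''(0)n)^{-1/2}$. By (c) and $\phi(x)\le C/(1+x^2)$, the event $\{|V_n-y|>K_0\}$ contributes at most $C/(K_0\sqrt n)$ to the left-hand side. As $\phi$ is bounded, taking $K_0$ large proves (d). $\square$

### A.2 Proof of Lemma 3.4(i)

We first show that, for $|\varepsilon|\le2/\sqrt n$ and $x\ge0$,
$$
p_n(x):=\mathbf P_n\Big(f_n\le\min_{k\le n}f_k+x\Big)\le\frac{C(1+x)}{\sqrt n}. \tag{A.1}
$$
By monotonicity, we may assume that $x$ exceeds a large constant. We may also assume $m:=\lceil x^2\rceil\le n$, since otherwise the bound is trivial. By Lemma A.1(a),
$$
\mathbf P_m(f_m\le-3x)\ge\mathbf P_m(V_m\le-5\sqrt m)\ge c .
$$

Let $1\le k\le n$. Cutting at time $n-k$ gives $p_n(x)\le Cp_k(x+O(K))$, with the same $\varepsilon$ on both sides. Next paste three pieces of lengths $k$, $m$ and $2n+1-k-m$, and write $\underline f_j=\min_{i\le j}f_i$. With $\mathbf P_{2n+1}$-probability at least $c\,p_n(x)$, we have both
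$$
f_k\le\underline f_k+x+O(K)\qquad\text{and}\qquad f_{k+m}\le f_k-3x+O(K).
$$
As $x$ is large, these imply $\underline f_k-\underline f_{k+m}\ge x$. Now sum over $1\le k\le n$. Each decrement of $\underline f$ is counted at most $m$ times, so Lemma A.1(b) gives
$$
c\,n\,x\,p_n(x)\le m\,\mathbf E_{2n+1}\big[-\underline f_{2n+1}\big]\le Cx^2\sqrt n .
$$
This is (A.1).

The laws of the reversed trajectories $(V_{n-k}-V_n)_{k\le n}$ also satisfy (P1) and (P2). Applying (A.1) to them, with $-\varepsilon$ in place of $\varepsilon$, gives
$$
\mathbf P_n\Big(\min_{k\le n}f_k\ge-x\Big)\le\frac{C(1+x)}{\sqrt n}. \tag{A.2}
$$

For $n\ge3$, use (P1) to cut the trajectory into three independent pieces of comparable lengths. On the event of Lemma 3.4(i), three things happen:

- the first piece stays above $-x-O(K)$;
- the third piece ends within $y+1+O(K)$ of its own minimum;
- given these two, the middle piece ends in a prescribed interval of bounded length.

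Multiplying the bounds (A.2), (A.1) and Lemma A.1(c) proves the claim. The cases $n\le2$ are trivial. $\square$

### A.3 Proof of Lemma 3.4(ii)

Let $G(A)$ be the set of trajectories with $\min_kf_k\ge-A$ and $f_n\le A$. Let $E_k$ be the event that $|f_n|\le K_0$ and that $f$ attains its minimum at time $k$. By Lemma A.1(d),
$$
\sum_{k=0}^n\mathbf P_n(E_k)\ge\frac c{\sqrt n}.
$$
The events $E_0$ and $E_n$ are contained in $G(K_0)$.

For $0<k<n$, write $f\in E_k$ as $g\oplus h$, where $g$ has $k$ steps. The rotated trajectory $h\oplus g$ is non-negative along $h$. Afterwards it takes the values $f_n-f_k+f_j\ge f_n\ge-K_0$, and it ends at $f_n$. So it belongs to $G(K_0)$.

Cut with the first inequality of (P1), exchange the two independent pieces, and paste with the second inequality. This gives
$$
\mathbf P_n(E_k)\le C\,\mathbf P_n(G(K_1)),\qquad K_1=K_0+O(K),
$$
uniformly in $k$. Summing over the $n+1$ values of $k$ yields $\mathbf P_n(G(K_1))\ge c\,n^{-3/2}$. $\square$
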